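\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bZ{\mathbb{Z}}
\def\bR{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bJ{\mathbb{J}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\la{\langle}
\def\ra{\rangle}
\def\ph{\varphi}
\def\Tr{\operatorname{Tr}}

\title{Debye's Law for Lattice Bosons at Fixed Coupling: \\ the Phonon Free Energy in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Debye's $T^4$ law, up to a logarithmic factor in the upper bound, for the three-dimensional quantum phase model, which describes lattice bosons at large filling. The interaction is weak but fixed, the chemical potential is arbitrary, and the temperature may be taken arbitrarily small after the thermodynamic limit.
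\end{abstract}

\section{Introduction}

The work of Lee, Huang and Yang \cite{LHY} on the dilute Bose gas contains two predictions. The first is an expansion of the ground state energy density $e(\rho)$. The second builds on Landau \cite{La} and Bogoliubov \cite{Bo} and asserts that the only low-lying excitations are phonons. In thermodynamic terms it says that, at fixed density, the free energy density obeys Debye's law
\begin{equation}\label{eq:debye}
e(\rho)-f(\rho,T)\simeq \frac{\pi^2}{90}\,\frac{T^4}{c_s^3}\qquad\text{as } T\to0,
\end{equation}
where $c_s$ is the velocity of sound.

The first prediction is now a theorem. The lower bound is due to Fournais and Solovej \cite{FS1,FS2}. The upper bound was completed by Basti, Brooks, Cenatiempo, Olgiati and Schlein, for hard spheres in \cite{BBCOS1} and for all repulsive potentials of compact support in \cite{BBCOS2}. Much less is known about the second prediction. Bogoliubov's excitation spectrum has been derived in limits where the interaction is scaled with the size of the system \cite{Se,DN,BBCS}. In the thermodynamic limit, condensation was recently obtained in \cite{OAI}, and the free energy was computed to Lee-Huang-Yang precision in \cite{HHNST,HHST,FJGMOT}. The errors in the latter papers do not vanish with $T$, so they exceed the right side of \eqref{eq:debye} once $T$ is small. For quantum lattice systems, Goldstone modes can be constructed \cite{Ko}, but this does not limit the number of low-lying states. The analogue of \eqref{eq:debye} is known for the Heisenberg ferromagnet \cite{CGS}, whose ground states are explicit product states.

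The difficulty is that neither term on the left of \eqref{eq:debye} can be computed to precision $T^4$ when the coupling is fixed. To our knowledge, the exponent in \eqref{eq:debye} has not been established for any interacting superfluid. In this paper we establish it for lattice bosons, by comparing the two terms directly.

Let $\Lambda=(\bZ/L\bZ)^3$. On $\ell^2(\bZ^\Lambda)$, let $n_x$ be multiplication by the occupation number at $x$, and let $(S_x\Psi)(n)=\Psi(n+\delta_x)$. After Fourier transformation, $n_x=-i\partial_{\ph_x}$ and $S_x=e^{-i\ph_x}$. For $\eta>0$ and $\mu\in\bR$ we consider
\begin{equation}\label{eq:H}
H=W-\cK,\qquad W(n)=\eta^2\sum_{x\in\Lambda}(n_x-\mu)^2,\qquad \cK=\sum_{(x,y)}S_x^*S_y ,
\end{equation}
where the last sum runs over ordered pairs of nearest neighbours. This is the quantum phase (or rotor) model \cite{FWGF}. It arises from the Bose-Hubbard model at a large filling $\rho$ by replacing $a_x$ with $\sqrt\rho\,S_x$ and counting occupation numbers from a large integer. The harmonic approximation predicts $c_s=2\eta$.

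Let $E_L=\inf\operatorname{spec}H$, $e_L=L^{-3}E_L$ and $f_L(T)=-TL^{-3}\log\Tr e^{-H/T}$. Every hopping term has norm one. Cutting a large torus into smaller ones therefore shows that the limits $e$ and $f(T)$ exist as $L\to\infty$, and that
\begin{equation}\label{eq:finite}
|e_L-e|+|f_L(T)-f(T)|\le C/L
\end{equation}
uniformly in $T$. Our result is the following.

\begin{theorem}\label{thm:main}
There are constants $\eta_0,c,C>0$ such that
\begin{equation}\label{eq:main}
c\,\frac{T^4}{\eta^3}\;\le\; e-f(T)\;\le\; C\,\frac{T^4}{\eta^3}\,|\log T|^{15}
\end{equation}
for all $0<\eta\le\eta_0$, all $\mu\in\bR$ and all $0<T\le\eta^3$.
\end{theorem}

Since $f$ is concave, the entropy density $s(T)$ lies between $(e-f(T))/T$ and $(e-f(2T))/T$. Hence $s(T)=T^{3+o(1)}$ as $T\to0$. The finite-volume estimates below never use that $\mu$ is the same at all sites, so they also apply in an arbitrary external potential.

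Theorem \ref{thm:main} falls short of \eqref{eq:debye} in two respects. It does not identify the constant, and it loses a logarithmic factor in the upper bound. It also does not cover the continuum gas or the Bose-Hubbard model at finite filling, because we use that the hopping amplitude does not depend on the occupation numbers.

The main part of the proof is the upper bound. We pin the longest density waves, at a cost in free energy of order $T^4$ up to logarithms. We then show that the pinned system forgets its initial configuration, whatever it is, within the imaginary time $1/T$. This rests on two pointwise bounds for the second differences of the logarithm of the wave function, one from each side.

The first bound is a form of the Lorentzian property of Br\"and\'en and Huh \cite{BH} (see also \cite{ALOV}). It is related to the Lee-Yang property of quantum ferromagnets \cite{SF,WBGL}, which was used in \cite{RT} to prove a spectral gap in an external field. The second bound combines a Gaussian decoupling, as in \cite{BB}, with a second moment argument over random paths, in the spirit of \cite{BPP,AMMSS,GS}. We prove both bounds from scratch.

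\medskip

{\it Notation.} Constants $c,C>0$ do not depend on any parameter, and $\eta$ is always assumed small enough. Inequalities between matrices are meant in the sense of quadratic forms. We write $I$ for the identity, $\bJ$ for the matrix with all entries equal to one, and $A\circ B$ for the entrywise product. We often use Schur's theorem: if $A\ge0$ and $B\le B'$, then $A\circ B\le A\circ B'$. In particular, the entrywise exponential of a non-negative matrix is non-negative. Since shifting all $n_x$ by an integer is unitary and commutes with $\cK$, we assume $\mu\in[0,1)$.

\section{The pinned transfer operator}

Let $M\ge1/\eta$ be an integer; $1/M$ will be the momentum below which density waves are pinned. We set
\begin{equation}\label{eq:param}
\begin{gathered}
t_*=1/\eta,\qquad \ell=M^{40},\qquad L=2\ell,\qquad \lambda=5\log M,\\
R=\lceil C_0M\log^3M\rceil,\qquad \beta=(M+R)\,t_* ,
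\end{gathered}
\end{equation}
with a large constant $C_0$ that is fixed in Section \ref{sec:fact}. For a momentum $q\in(2\pi/L)\bZ^3$ modulo $2\pi\bZ^3$, let $|q|$ be its distance from zero and $\la q\ra=|q|+1/\ell$. We define translation invariant matrices $U,V,\Theta$ on $\Lambda$ through their symbols
\begin{equation}\label{eq:kernels}
\begin{gathered}
\widehat U(q)=\eta^2\max\Big\{1,\frac1{M^2\la q\ra^2}\Big\},\qquad V=U-\eta^2I,\\
\widehat\Theta(q)=\eta\,\log^2\Big(\frac{20}{\la q\ra}\Big)\max\Big\{\frac1{\la q\ra},\frac1{M\la q\ra^2}\Big\}.
\end{gathered}
\end{equation}
In the harmonic approximation, replacing the interaction $\eta^2I$ by $U$ raises all phonon frequencies to at least about $\eta/M$. Up to the logarithm, $\Theta$ is the pair kernel of the corresponding Gaussian ground state. The next lemma is proved in Appendix \ref{app}; $-\Delta$ denotes the lattice Laplacian.

\begin{lemma}\label{lm:kernels}
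The matrix $V$ is non-negative, its rank is $m\le CL^3/M^3$, and
\begin{equation}\label{eq:V}
\|V\|\le\frac{\eta^2\ell^2}{M^2},\qquad \|\Delta V\|\le\frac{\eta^2}{M^2},\qquad V(x,x)\le\frac{C\eta^2}{M^3}.
\end{equation}
Moreover,
\begin{equation}\label{eq:Theta}
\Theta(x,x)\le C\eta,\qquad \Theta\le C\eta^{-1}M\log^2M\;U,\qquad U\circ\Theta\le C\eta\,U .
\end{equation}
\end{lemma}

We write $|g|_V^2=\la g,Vg\ra$. For $\xi\in\bR^\Lambda$ we define
\[ W_\xi(n)=W(n)+|n-\xi|_V^2,\qquad H_\xi=W_\xi-\cK . \]
We also need an operator that creates and removes particles with a very small amplitude. Let $G$ have the kernel $G(n,n')=e^{-\lambda|n-n'|^2}$. Then
\begin{equation}\label{eq:G}
G(n,n')\ge\delta_{n,n'},\qquad \|G\|\le\exp(3L^3M^{-5}).
\end{equation}
The pinned transfer operator is
\begin{equation}\label{eq:T}
\cT_\xi=\big(e^{-t_*H_\xi}G\big)^R\big(e^{-t_*H}G\big)^M .
\end{equation}
Its kernel is strictly positive. Let $\cB=\{n\in\bZ^\Lambda:|n|\le L^2\}$, where $|n|$ is the Euclidean norm.

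Theorem \ref{thm:main} follows from three propositions. The first says that pinning is cheap, the second that $\cT_\xi$ is almost of rank one, and the third provides a trial state.

\begin{proposition}\label{prop:trace}
There is $\xi\in\bR^\Lambda$ such that
\[ \sum_{n\in\cB}\cT_\xi(n,n)\ge\exp\big(-CL^3M^{-3}\log^6M\big)\,\Tr e^{-\beta H}. \]
\end{proposition}

\begin{proposition}\label{prop:fact}
For all $\xi\in\bR^\Lambda$ and $n,n'\in\cB$,
\[ \frac12\le\frac{\cT_\xi(n,n')\,\cT_\xi(0,0)}{\cT_\xi(n,0)\,\cT_\xi(0,n')}\le2 . \]
\end{proposition}

\begin{proposition}\label{prop:trial}
For $0<T\le\eta$ we have $f(T)\le e-cT^4/\eta^3$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The lower bound is Proposition \ref{prop:trial}. For the upper bound, take $\xi$ from Proposition \ref{prop:trace}. For $n\in\cB$ put $u(n)=\cT_\xi(n,0)$ and $u'(n)=\cT_\xi(0,n)/\cT_\xi(0,0)$. By Proposition \ref{prop:fact},
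\[ \|\cT_\xi\|\ge\frac12\|u\|\|u'\|\ge\frac12\sum_{n\in\cB}u(n)u'(n)\ge\frac14\sum_{n\in\cB}\cT_\xi(n,n). \]
On the other hand, $H_\xi\ge H$ and \eqref{eq:G} give $\|\cT_\xi\|\le\exp(CL^3M^{-3})\,e^{-\beta E_L}$. Therefore
\[ e_L-f_L(1/\beta)\le C\beta^{-1}M^{-3}\log^6M . \]
The error in \eqref{eq:finite} is smaller than this. Since $M^{-1}\le C(\eta\beta)^{-1}\log^3M$, we obtain
\[ e-f(1/\beta)\le C\eta^{-3}\beta^{-4}\log^{15}M . \]
Given $T\le\eta^3$, choose the largest $M$ for which $\beta\le1/T$. Then $1/\eta\le M\le1/T$ and $T\le1/\beta\le2T$. As $f$ is non-increasing, \eqref{eq:main} follows.
\end{proof}

\section{Trace of the pinned transfer operator}

In this section we prove Proposition \ref{prop:trace}. The point is that long density waves hardly move during the imaginary time $\beta$, because the particle number is locally conserved.

\begin{proof}[Proof of Proposition \ref{prop:trace}]
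Let $Z(\beta)=\Tr e^{-\beta H}$ and let $\la\cdot\ra_\beta$ be the Gibbs state. Let $\bP$ be the probability measure on periodic paths $(n(t))_{0\le t\le\beta}$ given by the Feynman-Kac formula for $Z(\beta)$. By \eqref{eq:G} and $V\ge0$,
\begin{equation}\label{eq:FK}
\sum_{n\in\cB}\cT_\xi(n,n)\ge Z(\beta)\;\bE\Big[\exp\Big(-\int_0^\beta|n(t)-\xi|_V^2\,dt\Big);\,n(0)\in\cB\Big].
\end{equation}

Jensen's inequality, $\|\cK\|\le6L^3$ and $\beta\eta^2\ge1$ give
\[ \frac\beta2\la H\ra_\beta\le\log Z(\beta/2)-\log Z(\beta)\le C\beta L^3 . \]
Hence $\bE|n(0)|^2\le CL^3/\eta^2$, and $\bP(n(0)\notin\cB)\le1/4$.

For $g\in\bR^\Lambda$ let $X=\la g,n\ra$. The function $t\mapsto\bE[X(t)X(0)]$ is a positive combination of exponentials, so it is convex. Its derivative at $t=0$ is $-\frac12\la[X,[H,X]]\ra_\beta$. Since
\[ [X,[H,X]]=\sum_{(x,y)}(g(x)-g(y))^2S_x^*S_y , \]
we find $\bE|X(t)-X(0)|^2\le2t\la g,-\Delta g\ra$. We sum this over an eigenbasis of $V$ and use \eqref{eq:V}:
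\[ \bE\int_0^\beta|n(t)-n(0)|_V^2\,dt\le\beta^2\Tr(-\Delta V)\le Cm\log^6M . \]
By Markov's inequality there is an event of probability at least $1/2$ on which $n(0)\in\cB$ and the last integral is at most $Cm\log^6M$.

Finally, $\beta\|V\|\le L^2$. The projection of $\cB$ onto the range of $V$ is covered by $(3L^3)^m$ balls of radius $1/L$. For the centre $\xi$ of one of these balls, the above event has a part of probability at least $\frac12(3L^3)^{-m}$ on which also $\beta|n(0)-\xi|_V^2\le1$. On this part, the integral in \eqref{eq:FK} is at most $Cm\log^6M$. Since $m\le CL^3/M^3$ and $\log L\le C\log M$, the claim follows.
\end{proof}

\section{Factorization of the pinned transfer operator}
\label{sec:fact}

We now prove Proposition \ref{prop:fact}. For a positive function $\Psi$ on $\bZ^\Lambda$ and $n\in\bZ^\Lambda$, we define the matrix
\begin{equation}\label{eq:K}
K_n(x,y)=1-\frac{\Psi(n)\,\Psi(n+\delta_x+\delta_y)}{\Psi(n+\delta_x)\,\Psi(n+\delta_y)},\qquad x,y\in\Lambda .
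\end{equation}
It plays the role of the Hessian of $-\log\Psi$. It is convenient to add a point $o$ to $\Lambda$, with $\delta_o=0$.

We approximate the semigroups in \eqref{eq:T} by Trotter products with step $\tau=t_*/N$. A {\it layer} is a product, in any order, of
\begin{itemize}
\item $N$ hopping factors $e^{\tau\cK}$,
\item at most $N$ potential factors $e^{-\tau W}$ or $e^{-\tau W_\xi}$,
\item exactly one factor $G$.
\end{itemize}
The following proposition bounds $K_n$ from above, for every configuration and for all initial data. It is the central estimate of the paper, and we prove it in Section \ref{sec:semi}.

\begin{proposition}\label{prop:semi}
There is a matrix $\Xi$ on $\Lambda$, depending only on $\eta$ and $M$, with
\[ 0\le\Xi-\bJ\le C\Theta \]
and the following property. If $\Psi$ is obtained by applying $M$ layers to a bounded function $\Psi_0\ge0$, $\Psi_0\neq0$, then
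\begin{equation}\label{eq:semi}
(\bJ-K_n)\circ\Xi\ge\bJ\qquad\text{for all } n\in\bZ^\Lambda .
\end{equation}
\end{proposition}

Inequality \eqref{eq:semi} can be rewritten as $K_n+K_n\circ(\Xi-\bJ)\le\Xi-\bJ$. By Schur's theorem,
\begin{equation}\label{eq:Kup}
K_n\ge0\quad\Longrightarrow\quad K_n\le C\Theta .
\end{equation}

To compare $\Psi$ with a second positive function $\Phi$, we set
\[ \phi_n(x)=1-\frac{\Phi(n+\delta_x)\,\Psi(n)}{\Phi(n)\,\Psi(n+\delta_x)} . \]
For $0<\kappa\le1$, we say that the pair $(\Psi,\Phi)$ has property $\cP(\kappa)$ if
\begin{equation}\label{eq:P}
\phi_n\otimes\phi_n\le\kappa K_n\qquad\text{for all } n\in\bZ^\Lambda .
\end{equation}
This implies $K_n\ge0$. Since $K_n(x,x)<1$, it also implies $|K_n(x,y)|\le1$ and $\phi_n(x)^2\le\kappa$.

\begin{lemma}\label{lm:pres}
Let $\Psi,\Phi$ be bounded and positive. Property $\cP(\kappa)$ is preserved when both functions are multiplied by $e^{-\tau W}$, and when $e^{\tau\cK}$ or $G$ is applied to both.
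\end{lemma}

\begin{proof}
Multiplication by $e^{-\tau W}$ does not change $\phi_n$. It adds to $K_n$ the diagonal matrix with entries $(1-e^{-2\tau\eta^2})(1-K_n(x,x))\ge0$. This proves the first claim.

For the other two, define a symmetric matrix $A_n$ on $\Lambda\cup\{o\}\cup\{*\}$ by
\[ A_n(x,y)=\Psi(n+\delta_x+\delta_y),\qquad A_n(x,*)=\Phi(n+\delta_x),\qquad A_n(*,*)=(1-\kappa)\frac{\Phi(n)^2}{\Psi(n)} \]
for $x,y\in\Lambda\cup\{o\}$. Up to a congruence with a positive diagonal matrix, the Schur complement of the positive entry $A_n(o,o)$ is
\[ -\begin{pmatrix}K_n&\phi_n\\ \phi_n^{\,t}&\kappa\end{pmatrix}. \]
Hence $\cP(\kappa)$ holds if and only if every $A_n$ has at most one positive eigenvalue.

Fix $x,y\in\Lambda\cup\{o\}$ and $s>0$, and consider the map
\begin{equation}\label{eq:elem}
\Psi(n)\mapsto\Psi(n)+s\Psi(n'),\qquad n'=n+\delta_y-\delta_x .
\end{equation}
The row $y$ of $A_n$ equals the row $x$ of $A_{n'}$. Both matrices have at most one positive eigenvalue, and $A_n(y,y)$ and $A_{n'}(x,x)$ are positive. Therefore both matrices are non-positive on the hyperplane annihilated by this common row. The same is then true of $A_n+sA_{n'}$, which consequently has at most one positive eigenvalue. The matrix associated with the new pair of functions differs from $A_n+sA_{n'}$ only in the entry $(*,*)$. This entry can only have decreased, by Cauchy-Schwarz and $\kappa\le1$. Thus \eqref{eq:elem} preserves $\cP(\kappa)$.

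Up to positive constants, $e^{\tau\cK}$ and $G$ are norm limits on $\ell^\infty$ of products of maps \eqref{eq:elem}. For $e^{\tau\cK}$ this holds because all shifts commute. For $G$ it follows from Jacobi's triple product formula, which gives
\[ \sum_{j\in\bZ}e^{-\lambda j^2}S_x^j=\mathrm{const}\prod_{k\ge1}\big(1+e^{-(2k-1)\lambda}S_x\big)\big(1+e^{-(2k-1)\lambda}S_x^*\big). \]
Since \eqref{eq:P} is a closed condition, the lemma follows.
\end{proof}

The pinning potential is not diagonal, so the first argument in this proof does not apply to it. With the upper bound on $K_n$, however, it improves the constant $\kappa$.

\begin{lemma}\label{lm:contr}
Suppose that $(\Psi,\Phi)$ has property $\cP(\kappa)$ and that $K_n\le C\Theta$ for all $n$. If $\tau$ is small enough, depending only on $\eta$ and $M$, then $(e^{-\tau W_\xi}\Psi,e^{-\tau W_\xi}\Phi)$ has property $\cP(\kappa/(1+\Gamma\tau))$, where
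\[ \Gamma=\frac{c\,\eta}{M\log^2M}. \]
\end{lemma}

\begin{proof}
Again $\phi_n$ is unchanged. The entries $1-K_n(x,y)$ are multiplied by $e^{-2\tau U(x,y)}$. Since $|K_n(x,y)|\le1$, the new matrix is
\[ K_n+2\tau\,(U-U\circ K_n)+O(\tau^2), \]
with an error that is uniform in $n$ and $\xi$. By Schur's theorem and \eqref{eq:Theta},
\[ U\circ K_n\le C\,U\circ\Theta\le U/4 . \]
As $U\ge\eta^2I$, the new matrix is at least $K_n+\tau U$ for small $\tau$. Finally, $U\ge\Gamma K_n$ by \eqref{eq:Theta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fact}]
In \eqref{eq:T} we replace $e^{-t_*H}$ by $(e^{-\tau W}e^{\tau\cK})^N$, and similarly for $H_\xi$. Fix $n'\in\bZ^\Lambda$ and $y\in\Lambda$, and apply the factors one by one to the indicator functions of $n'$ and of $n'-\delta_y$. After the first factor $G$ we have
\[ \Psi(n)=e^{-\lambda|n-n'|^2},\qquad \Phi(n)=\Psi(n+\delta_y). \]
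Then $K_n=(1-e^{-2\lambda})I$ and $\phi_n=K_n(\cdot,y)$, so $\cP(1)$ holds.

By Lemma \ref{lm:pres}, no factor other than $e^{-\tau W_\xi}$ increases $\kappa$. Whenever a factor $e^{-\tau W_\xi}$ is about to be applied, more than $MN$ hopping factors have already acted. The last $MN$ of them, each taken together with the non-hopping factors immediately before it, form $M$ layers. So \eqref{eq:Kup} holds at that moment, and Lemma \ref{lm:contr} applies. At the end we have $\cP(\kappa)$ with $\kappa=(1+\Gamma\tau)^{-RN}$.

Let $N\to\infty$. The kernels converge by Trotter's formula, and $\kappa\to e^{-\Gamma Rt_*}$. We fix $C_0$ in \eqref{eq:param} so large that $e^{-\Gamma Rt_*}\le L^{-20}$. From $\phi_n(x)^2\le\kappa$ we obtain
\[ \Big|\log\frac{\cT_\xi(n+\delta_x,n'-\delta_y)\,\cT_\xi(n,n')}{\cT_\xi(n,n'-\delta_y)\,\cT_\xi(n+\delta_x,n')}\Big|\le2L^{-10} \]
for all $n,n',x,y$. A point of $\cB$ is joined to $0$ by at most $L^{7/2}$ unit steps. Summing the last bound in both variables, we see that the logarithm of the ratio in Proposition \ref{prop:fact} is at most $2L^{-3}$ in absolute value.
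\end{proof}

\section{Upper bound on the second differences}
\label{sec:semi}

This section contains the proof of Proposition \ref{prop:semi}. We first write $\Psi$ as a sum over integer flows, with weights that are almost log-convex on each bond. We then add a particle by changing the flow along a random path. The matrix $\Xi$ measures how much two such paths overlap.

We start with a single bond. Let $\pi_\pm$ be independent Poisson processes of unit intensity on $[0,t_*]$, and let $j(t)=\pi_+([0,t])-\pi_-([0,t])$.

\begin{lemma}\label{lm:bond}
Let $t_1,\dots,t_{N'}\in[0,t_*]$ with $N'\le N$, and let
\[ F(j)=\exp\Big(-C\eta^2\tau\sum_ij(t_i)^2+\sum_ih_i\,j(t_i)+h_*\,j(t_*)\Big) \]
with arbitrary real $h_i,h_*$. Then $w(a)=\bE[F(j);\,j(t_*)=a]$ satisfies
\begin{equation}\label{eq:bond}
w(a+1)^2\le e^{C'\eta}\,w(a)\,w(a+2)\qquad\text{for all } a\in\bZ,
\end{equation}
where $C'$ depends only on $C$.
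\end{lemma}

\begin{proof}
Let $1_s$ be the indicator function of $[s,t_*]$. Since $\eta^2t_*=\eta$,
\begin{equation}\label{eq:Fconv}
F(j+1_s)\,F(j+1_{s'})\le e^{2C\eta}F(j)\,F(j+1_s+1_{s'}).
\end{equation}
The flux $j(t_*)$ can be raised by adding a point to $\pi_+$ or by removing a point from $\pi_-$. We mix these two operations according to the number $k$ of points of $\pi_+$. Let $\chi(k)=\min\{1,\max\{0,k/t_*-1\}\}$, and define a random measure on $[0,t_*]$ by
\[ \nu(ds)=\frac{\chi(k+1)}{k+1}\,ds+\frac{1-\chi(k)}{t_*}\,\pi_-(ds). \]
We use Mecke's formula \cite[Chapter 4]{LP}: a Poisson process $\pi$ of unit intensity satisfies $\bE\sum_{s\in\pi}g(s,\pi)=\int\bE\,g(s,\pi+\delta_s)\,ds$ for $g\ge0$. It gives
\[ \bE\Big[\int F(j+1_s)\,\nu(ds);\,j(t_*)=a\Big]=\bE\big[\big(\chi(k)+1-\chi(k)\big)F(j);\,j(t_*)=a+1\big]=w(a+1). \]
By Cauchy-Schwarz and \eqref{eq:Fconv},
\[ w(a+1)^2\le e^{2C\eta}\,w(a)\;\bE\Big[\iint F(j+1_s+1_{s'})\,\nu(ds)\nu(ds');\,j(t_*)=a\Big]. \]
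We apply Mecke's formula again. The last expectation equals $\bE[\Omega(k)F(j);\,j(t_*)=a+2]$, where
\[ \Omega(k)=\frac{k}{k-1}\chi(k-1)^2+2\chi(k)\big(1-\chi(k-1)\big)+\big(1-\chi(k)\big)^2+\frac{k}{t_*^2}\big(1-\chi(k-1)\big)^2 . \]
The four terms come, respectively, from two additions, one addition and one removal, the removal of two distinct points, and the diagonal of $\pi_-\otimes\pi_-$. The first term is zero unless $k>t_*+1$, and the last is zero unless $k<2t_*+1$. Also $|\chi(k)-\chi(k-1)|\le1/t_*$. Hence $\Omega(k)\le1+C/t_*=1+C\eta$ for all $k$.
\end{proof}

Next we decouple the bonds. We number the layers by $k=0,\dots,M-1$, where layer $0$ is applied last. For a bond $b=(x,x+\mathbf e_i)$, $i=1,2,3$, we set $\partial\delta_b=\delta_x-\delta_{x+\mathbf e_i}$, so that $\partial\partial^*=-\Delta$. A {\it flow} is a collection $u=(j_k,s_k)_{0\le k<M}$ of integer valued functions, $j_k$ on the bonds and $s_k$ on $\Lambda$. We write
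\[ \operatorname{div}u=\sum_k(\partial j_k+s_k),\qquad \nu_k=\sum_{l>k}(\partial j_l+s_l), \]
and we define the quadratic form
\begin{equation}\label{eq:Q1}
Q_1(u)=C\eta\sum_k\big(|j_k|^2+|\nu_k|^2+|s_k|^2\big)+2M^2t_*\sum_k|s_k|_V^2 .
\end{equation}

\begin{lemma}\label{lm:dec}
The function $\Psi$ in Proposition \ref{prop:semi} is a superposition, with non-negative weights, of functions of the form
\begin{equation}\label{eq:flows}
n\mapsto\sum_{u:\,\operatorname{div}u=n-n'}\mathcal F(u),\qquad \mathcal F(u)=e^{-Q_1(u)-\lambda|s|^2+\la h,s\ra}\prod_{k,b}w_{k,b}(j_{k,b}).
\end{equation}
Here $n'\in\bZ^\Lambda$, $h$ is a real vector, and every $w_{k,b}$ is positive and satisfies \eqref{eq:bond}.
\end{lemma}

\begin{proof}
By linearity we may assume that $\Psi_0$ is the indicator function of a configuration $n'$. Up to a constant, $e^{t\cK}$ is the transition kernel of a process in which each bond carries an independent copy of the flux in Lemma \ref{lm:bond}. Let $j_k(t)$ be the vector of these fluxes in layer $k$, let $j_k=j_k(t_*)$, and let $s_k$ be the jump produced by $G$ in that layer. Then
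\[ \Psi(n)=\mathrm{const}\sum_se^{-\lambda|s|^2}\,\bE\Big[\exp\Big(-\tau\sum_iW_i(n_i)\Big);\,\operatorname{div}u=n-n'\Big]. \]
Here $W_i\in\{W,W_\xi\}$ is the potential in the $i$-th potential factor and $n_i$ is the configuration on which it acts. If this factor occurs at time $t=t_i$ of layer $k=k_i$, then
\[ n_i-n'=\nu_k+\partial j_k(t)+\iota s_k\qquad\text{with }\iota\in\{0,1\}. \]
By Cauchy-Schwarz and $\|\partial^*V\partial\|\le\eta^2/M^2$,
\begin{align*}
\eta^2|n_i-n'|^2&\le C\eta^2\big(|\nu_k|^2+|j_k(t)|^2+|s_k|^2\big),\\
|n_i-n'|_V^2&\le\frac{2\eta^2}M\Big(|j_k(t)|^2+\sum_l|j_l|^2\Big)+2M\sum_l|s_l|_V^2 .
\end{align*}

Collect the finitely many numbers $j_{k_i,b}(t_i)$, $j_{k,b}$, $s_{k,x}$ in a vector $z$. The exponent $\tau\sum_iW_i(n_i)$ is the sum of an affine function and a quadratic form $Q(z)$. Each layer has at most $N$ potential factors, so the last two bounds give
\[ Q\le Q_0+Q_1,\qquad Q_0=C\eta^2\tau\sum_i|j_{k_i}(t_i)|^2, \]
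if the constant in \eqref{eq:Q1} is large enough. Therefore
\[ e^{-Q(z)}=e^{-Q_0(z)-Q_1(z)}\;\bE_Y\,e^{\la Y,z\ra}, \]
where $Y$ is a real, centred Gaussian vector with covariance $2(Q_0+Q_1-Q)$. For fixed $Y$, both $Q_0$ and the linear terms in the fluxes are sums over $(k,b)$, while $Q_1$ depends only on $u$. Taking the Poisson expectation at fixed $u$, we obtain \eqref{eq:flows} with weights $w_{k,b}$ of the type considered in Lemma \ref{lm:bond}.
\end{proof}

We now define the paths. They live on $\Lambda\times\bZ/2M\bZ$. To $h\in\{0,\dots,2M-1\}$ we assign the layer $k(h)=\min\{h,2M-1-h\}$. A {\it step} leads from $(x,h)$ to $(x+\mathbf e_i,h+\iota)$, with $i\in\{1,2,3\}$ and $\iota\in\{0,1\}$. A {\it path} $\gamma$ consists of fewer than $\ell$ consecutive steps, and $\omega_\gamma$ denotes its end point.

Each step raises $x_1+x_2+x_3$ by one modulo $L=2\ell$. Hence a path visits each site of $\Lambda$ at most once, and two paths run through their common steps in the same order.

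A path $\gamma$ starting at $(x,0)$ defines a flow $u[\gamma]$ with $\operatorname{div}u[\gamma]=\delta_x$, as follows. A step from $(y,h)$ in direction $\mathbf e_i$ contributes $1$ to $j_{k(h)}$ on the bond $(y,y+\mathbf e_i)$. The end point $(z,h)$ contributes $1$ to $s_{k(h)}$ at $z$. To the point $o$ we assign the empty path, with $u=0$.

For two paths, let $|\gamma\cap\gamma'|$ be the number of common steps. With $\epsilon=C\eta$ we set
\begin{equation}\label{eq:O}
\begin{split}
\cO(\gamma,\gamma')&=(1+\epsilon)^{|\gamma\cap\gamma'|}\,\cE(\omega_\gamma,\omega_{\gamma'}),\\
\cE\big((z,h),(z',h')\big)&=\exp\Big(\delta_{h,h'}\big[(4\lambda+C\eta)\,\delta_{z,z'}+8M^2t_*V(z,z')\big]\Big),
\end{split}
\end{equation}
and $\cO=1$ if one of the two is the empty path. The kernel $\cO$ is positive semi-definite. It is invariant under translations of $\Lambda\times\bZ/2M\bZ$.

\begin{lemma}\label{lm:psd}
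Let $\Psi$ be as in Proposition \ref{prop:semi}, and let the constants in \eqref{eq:O} be large enough. For every $n$, the kernel
\[ \Psi(n+\delta_x+\delta_y)\,\cO(\gamma,\gamma') \]
is positive semi-definite. Here $\gamma$ and $\gamma'$ run over the empty path and all paths starting in $\Lambda\times\{0\}$, and $x,y\in\Lambda\cup\{o\}$ are their starting sites.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:dec} we may assume that $\Psi$ has the form \eqref{eq:flows}. Shifting the summation variable, we get
\[ \Psi(n+\delta_x+\delta_y)=\sum_{u:\,\operatorname{div}u=n-n'}\mathcal F(u+u[\gamma]+u[\gamma']). \]
It is enough to treat a single $u$. By \eqref{eq:bond}, the $2\times2$ matrix
\[ \big(w_{k,b}(j_{k,b}+a+a')\,e^{C'\eta\,aa'}\big)_{a,a'\in\{0,1\}} \]
is non-negative. All $j_{k,b}[\gamma]$ belong to $\{0,1\}$. Let $Q_2=Q_1+\lambda|s|^2$, and use the same symbol for the associated bilinear form. The kernel $\exp(-Q_2(u+u'+u'')+2Q_2(u',u''))$ has rank one in $(u',u'')$. By Schur's theorem, the kernel
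\begin{equation}\label{eq:psd1}
\mathcal F(u+u[\gamma]+u[\gamma'])\,\exp\Big(C'\eta\,\la j[\gamma],j[\gamma']\ra+2Q_2\big(u[\gamma],u[\gamma']\big)\Big)
\end{equation}
is positive semi-definite. By Schur's theorem again, it remains to show that the exponent in \eqref{eq:psd1} is bounded by $\log\cO(\gamma,\gamma')$ in the sense of quadratic forms.

Let $1_\gamma$ be the indicator function of the set of steps of $\gamma$. Clearly $j[\gamma]$ is the image of $1_\gamma$ under a fixed linear map of norm at most $C$. The same holds for $(\nu_k[\gamma])_k$. Indeed, the starting site does not contribute to any $\nu_k$, because $k(0)=0$. A step from $(y,h)$ to $(y',h')$ contributes $1(k(h')>k)-1(k(h)>k)$ to $\nu_k(y')$, and this is non-zero for at most one $k$. The terms involving $j$ and $\nu$ are therefore bounded by $C\eta\la1_\gamma,1_{\gamma'}\ra=C\eta|\gamma\cap\gamma'|$.

The terms involving only $s$ are
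\[ \delta_{k(h),k(h')}\big[(2\lambda+C\eta)\,\delta_{z,z'}+4M^2t_*V(z,z')\big], \]
where $(z,h)$ and $(z',h')$ are the end points. The matrix $\delta_{k(h),k(h')}$ is bounded by $2\delta_{h,h'}$, since $k(\cdot)$ is two-to-one. This gives \eqref{eq:O}.
\end{proof}

It remains to choose a probability measure on paths under which the overlap is small. We choose the number of steps uniformly in $\{0,\dots,\ell-1\}$. Independently of it, we choose independent uniform variables $v_0\in[1/4,3/4]$ and $v_1,v_2\in[1/4,3/8]$, and we put $v_3=1-v_1-v_2$. Given $v$, the steps are independent, and $(i,\iota)$ has probability
\[ v(i,\iota)=v_i\,v_0^{\iota}(1-v_0)^{1-\iota}. \]
Thus the path is a random walk with a random drift. The characteristic function of one step is
\[ \hat v(q,p)=\Big(\sum_{i=1}^3v_ie^{iq_i}\Big)\big(1-v_0+v_0e^{ip}\big),\qquad p\in(\pi/M)\bZ\ \text{ modulo }2\pi . \]
Every sum of at most $\ell$ consecutive powers of $\hat v(q,p)$ is bounded in absolute value by
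\[ g_v(q,p)=\min\big\{\ell,\;2/|1-\hat v(q,p)|\big\}. \]
The average over the drift produces the decay we need. We show in Appendix \ref{app} that
\begin{equation}\label{eq:vel}
\frac{\eta}{2M}\sum_p\big(\bE_v\,g_v(q,p)\big)^2\le C\,\widehat\Theta(q).
\end{equation}

\begin{lemma}\label{lm:overlap}
For $x,y\in\Lambda$ let $\Xi(x,y)=\bE\,\cO(\gamma,\gamma')$, where $\gamma$ and $\gamma'$ are independent random paths starting at $(x,0)$ and $(y,0)$. Then $0\le\Xi-\bJ\le C\Theta$.
\end{lemma}

\begin{proof}
The lower bound holds because $\cO-1$ is positive semi-definite. For the upper bound, we first estimate $\cE$. By \eqref{eq:V}, the matrix $D=8M^2t_*V\ge0$ has entries at most $C\eta/M$ in absolute value, and $\|D\|\le8\eta\ell^2$. By Schur's theorem, its $a$-th entrywise power has norm at most $\|D\|D(z,z)^{a-1}$. Since $e^{4\lambda}=M^{20}\le\eta\ell^2$, we obtain
\begin{equation}\label{eq:Ebd}
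\cE(\omega,\omega')\le C\big(1+M^{20}\delta_{\omega,\omega'}\big),\qquad \|\cE-\bJ\|\le C\eta\ell^2 .
\end{equation}

Next consider two paths that start at the same point. Let $\cO(v,r;v',r')$ be the expectation of $\cO$, given their drifts $v,v'$ and their numbers of steps $r,r'$. Suppose first that $v=v'$ and $r=r'$. The two walks can only meet at equal times. By the standard bounds for trinomial and binomial probabilities, they meet at time $t<\ell$ with probability at most
\[ \frac C{1+t}\Big(\frac1{\sqrt{1+t}}+\frac1M\Big). \]
The number $\mathcal N$ of meetings therefore satisfies $\bE\,\mathcal N\le C(1+M^{-1}\log\ell)\le C_1$. The Markov property gives $\bE\binom{\mathcal N}a\le C_1^a$ for all $a$, and so $\bE(1+\epsilon)^{2\mathcal N}\le2$. By \eqref{eq:Ebd} and Cauchy-Schwarz,
\[ \cO(v,r;v,r)\le o(r)^2,\qquad o(r):=C\big(1+M^{10}(1+r)^{-1/4}\big). \]
Since $\cO$ is positive semi-definite and $\ell=M^{40}$, we conclude that
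\begin{equation}\label{eq:obd}
0\le\cO(v,r;v',r')\le o(r)\,o(r'),\qquad \frac1\ell\sum_{r<\ell}o(r)\le C .
\end{equation}

For general paths we use the identity $(1+\epsilon)^a=1+\epsilon\sum_{i<a}(1+\epsilon)^i$ to write
\begin{equation}\label{eq:expand}
\cO(\gamma,\gamma')-1=\big[\cE(\omega_\gamma,\omega_{\gamma'})-1\big]+\epsilon\sum_{\zeta\in\gamma\cap\gamma'}\cO(\gamma_{>\zeta},\gamma'_{>\zeta}).
\end{equation}
Here $\gamma_{>\zeta}$ is the part of $\gamma$ after the step $\zeta$. Let $\psi\in\bR^\Lambda$, regarded as a signed measure on $\Lambda\times\{0\}$, and let $P_v$ be the transition operator of the walk with drift $v$. We put
\[ \psi_{v,r}=\sum_{0\le t<\ell-r}P_v^t\psi,\qquad\text{so that}\qquad|\widehat\psi_{v,r}(q,p)|\le g_v(q,p)\,|\widehat\psi(q)| . \]
If the starting site has distribution $\psi$, the end point has distribution $\ell^{-1}\bE_v\psi_{v,0}$. By \eqref{eq:Ebd}, the first term in \eqref{eq:expand} contributes at most
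\[ C\eta\,\|\bE_v\psi_{v,0}\|^2 \]
to $\la\psi,(\Xi-\bJ)\psi\ra$.

Given $v$, the weight of making a step of type $(i,\iota)$ from $\omega$, followed by exactly $r$ further steps, is $\ell^{-1}v(i,\iota)\psi_{v,r+1}(\omega)$. By the Markov property and translation invariance, the second term in \eqref{eq:expand} contributes
\[ \epsilon\,\bE_{v,v'}\,\frac1{\ell^2}\sum_{r,r'}\cO(v,r;v',r')\Big(\sum_{i,\iota}v(i,\iota)v'(i,\iota)\Big)\la\psi_{v,r+1},\psi_{v',r'+1}\ra . \]
The sum in parentheses lies in $[0,1]$. We apply Plancherel's theorem to both contributions, and then use \eqref{eq:obd} and \eqref{eq:vel}:
\[ \la\psi,(\Xi-\bJ)\psi\ra\le\frac{C\eta}{2ML^3}\sum_{q,p}|\widehat\psi(q)|^2\big(\bE_v\,g_v(q,p)\big)^2\le C\la\psi,\Theta\psi\ra . \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:semi}]
Let $\Xi$ be as in Lemma \ref{lm:overlap}, and set $\Xi(o,\cdot)=\Xi(\cdot,o)=1$. We average the kernel in Lemma \ref{lm:psd} over independent paths. This shows that the matrix $\Psi(n+\delta_x+\delta_y)\,\Xi(x,y)$ on $\Lambda\cup\{o\}$ is non-negative. Up to a congruence with a positive diagonal matrix, the Schur complement of its entry $(o,o)$ is $(\bJ-K_n)\circ\Xi-\bJ$. This proves \eqref{eq:semi}.
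\end{proof}

\section{The trial state}

In this section we prove Proposition \ref{prop:trial}. We start from a state with almost minimal energy and with phase coherence. We then store one random bit in each box of side about $\eta/T$.

\begin{lemma}\label{lm:ref}
With $M$ and $L$ as in \eqref{eq:param}, there is a normalized $\Psi$ such that
\[ \la\Psi,H\Psi\ra\le E_L+3\eta L^3M^{-5},\qquad \la\Psi,\cos\ph_x\,\Psi\ra\ge1-C\eta\quad\text{for all }x\in\Lambda . \]
\end{lemma}

\begin{proof}
The operator $e^{-t_*H/2}Ge^{-t_*H/2}$ is compact and self-adjoint, and its kernel is positive. Its largest eigenvalue $\Lambda_0$ has a positive eigenvector, and $\Lambda_0\ge e^{-t_*E_L}$ by \eqref{eq:G}. Applying $e^{-t_*H/2}$ to this eigenvector, we obtain a normalized $\Psi>0$ with $e^{-t_*H}G\Psi=\Lambda_0\Psi$. By Jensen's inequality,
\[ e^{t_*\la\Psi,H\Psi\ra}\le\la\Psi,e^{t_*H}\Psi\ra=\Lambda_0^{-1}\la\Psi,G\Psi\ra\le\|G\|\,e^{t_*E_L}. \]
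With \eqref{eq:G}, this gives the energy bound.

Since $\Psi=\Lambda_0^{-M}(e^{-t_*H}G)^M\Psi$, Trotter's formula shows that $\Psi$ satisfies \eqref{eq:semi}. The diagonal entries of \eqref{eq:semi}, together with $\Theta(x,x)\le C\eta$, give
\[ \Psi(n+\delta_x)^2\le(1+C\eta)\,\Psi(n)\,\Psi(n+2\delta_x). \]
Hence
\[ \la\Psi,\cos\ph_x\,\Psi\ra=\sum_n\Psi(n+\delta_x)\,\frac{\Psi(n)+\Psi(n+2\delta_x)}2\ge(1+C\eta)^{-1/2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trial}]
Fix an integer $r\ge3$. Place $m'=\lfloor L/r\rfloor^3$ disjoint cubes $B$ of side $r$ in $\Lambda$. Choose translates $\psi_B$ of a single function, supported in these cubes, with
\[ 0\le\psi_B\le1,\qquad\|\psi_B\|^2\ge cr^3,\qquad\la\psi_B,-\Delta\psi_B\ra\le Cr . \]
Let $X_B=\la\psi_B,n\ra$, $\sigma^2=r^2/\eta$ and $\vartheta=10\sigma/\|\psi_B\|^2$. For $a\in\bR^{m'}$ and $s\in\{\pm1\}^{m'}$ we define
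\[ \chi_a=\prod_B\frac{e^{-(X_B-a_B)^2/4\sigma^2}}{(2\pi\sigma^2)^{1/4}},\qquad Y_s=\exp\Big(i\vartheta\sum_Bs_B\sum_x\psi_B(x)\sin\ph_x\Big). \]
Let $\cD(\varrho)=\int\chi_a\varrho\chi_a\,da$. With $\Psi$ from Lemma \ref{lm:ref}, our trial state is
\[ \varrho=\cD\Big(2^{-m'}\sum_sY_s\,\cD\big(|\Psi\ra\la\Psi|\big)\,Y_s^*\Big). \]

We first estimate its energy. The map $\cD$ multiplies the kernel of a state by
\[ \exp\Big(-\sum_B\big(X_B(n)-X_B(n')\big)^2/8\sigma^2\Big). \]
It therefore raises the energy by at most $\sum_B\la\psi_B,-\Delta\psi_B\ra/4\sigma^2\le Cm'\eta/r$. It changes the expectation of $\cos\ph_x$ by at most $1/8\sigma^2\le\eta$. The unitary $Y_s$ commutes with $\cK$, and for $x\in B$
\begin{equation}\label{eq:shift}
Y_s^*n_xY_s=n_x+s_B\vartheta\psi_B(x)\cos\ph_x .
\end{equation}
After averaging over $s$, it raises the energy by at most $\eta^2\vartheta^2\sum_B\|\psi_B\|^2\le Cm'\eta/r$. Thus
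\begin{equation}\label{eq:trialE}
\Tr H\varrho\le E_L+3\eta L^3M^{-5}+C_2m'\eta/r .
\end{equation}

To estimate the entropy $S(\varrho)$, consider random variables $(a,s,a',n)$ with joint density
\[ 2^{-m'}\,\big|(\chi_{a'}Y_s\chi_a\Psi)(n)\big|^2 . \]
Holevo's bound \cite{Ho,YO} states that the entropy of a mixture is at least the mutual information between the label of its components and the outcome of any measurement. We apply it to the label $a'$ and the measurement of $n$, and we obtain $S(\varrho)\ge\mathcal I(a';n)$.

Given $(a,s,n)$, the vector $a'$ is Gaussian with mean $(X_B(n))_B$ and covariance $\sigma^2I$. So $(a,s)\to n\to a'$ is a Markov chain. Moreover, $s$ is independent of $a$. Hence
\[ S(\varrho)\ge\mathcal I\big(a';(a,s)\big)\ge\mathcal I\big(s;(a,a')\big). \]
By \eqref{eq:shift},
\begin{align*}
\bE\big(a_B'-a_B-10\sigma s_B\big)^2&\le\sigma^2+2\int\|(X_B-a_B)\chi_a\Psi\|^2\,da\\
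&\quad+2\int\Big\|\vartheta\sum_x\psi_B(x)^2(1-\cos\ph_x)\chi_a\Psi\Big\|^2da\\
&\le(3+C\eta)\,\sigma^2 .
\end{align*}
In the last step we used $(1-\cos\ph_x)^2\le2(1-\cos\ph_x)$ and Lemma \ref{lm:ref}. By Chebyshev's inequality, the sign of $a_B'-a_B$ equals $s_B$ with probability at least $9/10$. The $s_B$ are independent and uniform, so Fano's inequality gives $S(\varrho)\ge m'/3$.

We insert this bound and \eqref{eq:trialE} in the Gibbs variational principle, and we let $M\to\infty$. The result is
\[ f(T)\le e+r^{-3}\big(C_2\eta/r-T/3\big). \]
The choice $r=\max\{3,\lceil6C_2\eta/T\rceil\}$ proves the proposition.
\end{proof}

\appendix

\section{Estimates for the kernels}
\label{app}

\begin{proof}[Proof of Lemma \ref{lm:kernels}]
The symbol of $V$ vanishes for $\la q\ra\ge1/M$, and $0\le\widehat V(q)\le\eta^2M^{-2}\la q\ra^{-2}$. The symbol of $-\Delta$ is at most $|q|^2$. This gives the bound on the rank and \eqref{eq:V}. The bound on $\Theta(x,x)$ follows by summing $\widehat\Theta$, because $|q|^{-2}\log^2(20/|q|)$ is locally integrable in three dimensions and $L\ge\ell$. Next,
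\begin{equation}\label{eq:ratio}
\widehat\Theta(q)/\widehat U(q)=\eta^{-1}\log^2(20/\la q\ra)\,\min\{1/\la q\ra,M\},
\end{equation}
which is at most $C\eta^{-1}M\log^2M$.

The symbol of $U\circ\Theta$ is $L^{-3}\sum_p\widehat U(p)\widehat\Theta(q-p)$. Of the two momenta $p$ and $q-p$, let $p_+$ be the one with the larger value of $\la\cdot\ra$, and let $p_-$ be the other. Then $\la p_+\ra\ge\la q\ra/2$, and so $\widehat U(p_+)\le4\widehat U(q)$. The ratio \eqref{eq:ratio} is non-increasing in $\la q\ra$. Therefore
\[ \widehat U(p)\widehat\Theta(q-p)\le\widehat U(p_+)\widehat\Theta(p_-)\le4\widehat U(q)\big(\widehat\Theta(p)+\widehat\Theta(q-p)\big). \]
Summing over $p$, we find $U\circ\Theta\le8\,\Theta(x,x)\,U\le C\eta U$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:vel}]
Since
\[ \frac1{2M}\sum_p\frac1{(\la q\ra+|p|)^2}\le\frac1{M\la q\ra^2}+\frac C{\la q\ra}, \]
it suffices to show that
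\begin{equation}\label{eq:vel2}
\bE_v\,g_v(q,p)\le\frac{C\log(20/\la q\ra)}{\la q\ra+|p|}.
\end{equation}
Let $k=|q|+|p|$. If $k\le1/\ell$, then \eqref{eq:vel2} follows from $g_v\le\ell$. We may thus assume $k>1/\ell$, so that $2k\ge\la q\ra+|p|$. Let
\[ d=|q_1-q_3|+|q_2-q_3|+|p|, \]
with distances taken modulo $2\pi$. All $v(i,\iota)$ are bounded below, and hence
\[ 1-|\hat v|\ge cd^2,\qquad|\hat v-e^{iq_3}|\le d . \]
If $d\le c_0k$ for a small constant $c_0$, then $|q_3|\ge ck$. The second inequality then gives $|1-\hat v|\ge ck$, which implies \eqref{eq:vel2}.

If $d>c_0k$, the first inequality gives $|1-\hat v|\ge ck^2$. This is enough when $k\ge1$. For $k<1$ we also have $\operatorname{Im}\hat v=A(v)+O(k^2)$, where
\[ A(v)=q_3+v_1(q_1-q_3)+v_2(q_2-q_3)+v_0p . \]
Combining the two bounds, we get $|1-\hat v|\ge c(k^2+|A(v)|)$. The random variable $A(v)$ is bounded by $Ck$, and its density is at most $C/d\le C/k$. Therefore
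\[ \bE_v\,g_v(q,p)\le\frac Ck\int_0^{Ck}\frac{dy}{k^2+y}\le\frac{C\log(20/k)}k , \]
and \eqref{eq:vel2} follows.
\end{proof}

\end{document}
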